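\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rk}{\mathrm{rank}}

\begin{document}
\title{Testing Minor-Closed Properties of General Graphs in Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Benjamini, Schramm and Shapira [STOC 2008] proved that planarity, and every other minor-closed property, is testable with a constant number of queries in graphs of bounded degree. We remove the degree bound. We design a query algorithm with few rounds of adaptivity and turn it into a streaming algorithm by the transformation of Fichtenberger and Peng [PODS 2022]. For an arbitrary input graph with $n$ vertices and $m$ edges, we obtain the following results.
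\begin{itemize}
\item Every minor-closed property can be $\epsilon$-tested with $\poly(1/\epsilon)$ passes and $O_\epsilon(\log n)$ bits in insertion-only streams, or $O_\epsilon(\log^4 n)$ bits in turnstile streams. The number of passes is optimal up to a polynomial. In the adjacency list model, $\tilde O_\epsilon(n/\sqrt m)$ queries suffice, which is nearly optimal for planarity.
\item These bounds hold for all monotone properties of graphs that exclude a fixed minor, and monotonicity cannot be dropped: some property of planar graphs requires $n^{\Omega(1)}$ queries, and $n^{\Omega(1)}/p$ space in $p$ passes. Thus, the theorem of Newman and Sohler that all properties of bounded-degree planar graphs are testable fails for unbounded degrees.
\end{itemize}
The main step is a local procedure that, after discarding an $\epsilon$-fraction of the edges of a minor-free graph, arranges the rest in a hierarchy of bounded depth.
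\end{abstract}

\section{Introduction}
Deciding whether a graph is planar is one of the oldest problems in graph algorithms. Planarity is closed under taking minors, as are outerplanarity, embeddability in a fixed surface and having treewidth at most a fixed number. For very large graphs, one relaxes the decision problem to \emph{property testing}: accept the graphs that have the property, and reject those in which more than an $\epsilon$-fraction of the edges must be changed to obtain it.

We study this problem for a graph $G$ with $n$ vertices and $m$ edges that arrives as a stream in adversarial order. The stream is either a list of the edges (\emph{insertion-only}) or a sequence of insertions and deletions (\emph{turnstile}). We make no assumption on $G$. In particular, almost all edges may be incident to vertices of very high degree. The known sublinear testers that bear on this problem fall into three groups.
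\begin{enumerate}
\item If $G$ has maximum degree $d=O(1)$, every minor-closed property is testable with a constant number of queries \cite{BSS10,HKNO09}. Kumar, Seshadhri and Stolman \cite{KSS19,KSS21} reduced this number to $\poly(d/\epsilon)$. These testers rely on cutting a minor-free graph into pieces of constant size, which is impossible already for a star.
\item If $G$ is \emph{promised} to exclude a fixed minor, then no degree bound is needed. Czumaj and Sohler \cite{CS19} test subgraph-freeness under this promise, and Esperet and Norin \cite{EN22} test all monotone properties. These testers search for a small forbidden subgraph. They cannot check the promise, since an expander of large girth is far from planar and has no small non-planar subgraph.
\item In streams, Huang and Peng \cite{HP19} test cycle-freeness of general graphs in one pass and $o(n)$ space. In random order, one can simulate constant-query testers for bounded-degree graphs \cite{MMPS17} and one-sided constant-query testers for general graphs \cite{CFPS20}. However, one-sided testing of planarity takes $\Omega(\sqrt n)$ queries \cite{CGR14}.
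\end{enumerate}
The usual ways of reducing degrees do not help. High-degree vertices cannot be ignored, and splitting a vertex preserves planarity only if one already knows an embedding. To the best of our knowledge, it was open whether planarity of sparse graphs of unbounded degree is testable with $o(n)$ queries, or with $o(n)$ space and few passes.

\subsection{Our results}
A property is \emph{monotone} if it is closed under taking subgraphs. Every minor-closed property other than the class of all graphs is monotone and excludes some clique $K_h$ as a minor. Our main result is the following.

\begin{theorem}\label{thm:stream}
Let $\PP$ be a monotone property whose members are $K_h$-minor-free, and let $\epsilon\in(0,1/2)$. There is an $\epsilon$-tester for $\PP$ that makes $(1/\epsilon)^{O_h(1)}$ passes over an arbitrary graph. It uses $f(\epsilon)\log n$ bits in insertion-only streams and $f(\epsilon)\log^4 n$ bits in turnstile streams, where the function $f$ depends only on $\PP$. If $\PP$ is minor-closed, then $f(\epsilon)\le 2^{2^{\poly(1/\epsilon)}}$.
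\end{theorem}

Assadi and N \cite{AN21} showed that already for cycle-freeness, a tester with $n^{o(1)}$ space needs $\Omega(1/\epsilon)$ passes. So the number of passes is optimal up to a polynomial. Theorem~\ref{thm:stream} is derived from a result on query algorithms.

\begin{theorem}\label{thm:query}
Let $\PP$, $\epsilon$ and $f$ be as above. There is an $\epsilon$-tester for $\PP$ that asks at most $f(\epsilon)$ random edge, degree and random neighbor queries in $(1/\epsilon)^{O_h(1)}$ rounds. With degree and neighbor queries alone, $\tilde O_\epsilon(n/\sqrt m)$ queries suffice in expectation.
\end{theorem}

The last bound is $\tilde O_\epsilon(\sqrt n)$ for graphs without isolated vertices. For planarity this is tight up to logarithmic factors by a standard example: it takes $\Omega(\sqrt n)$ queries to notice that $\sqrt n$ vertices of a path have been replaced by a clique.

In planar graphs of bounded degree, \emph{every} property is testable with a constant number of queries \cite{NS13}. For unbounded degrees, every property is testable with $\poly(\log n)$ queries in forests \cite{KY14} and in outerplanar graphs \cite{BKN16}. We show that this line of results does not extend to planar graphs.

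\begin{theorem}\label{thm:lower}
There are a property $\mathcal Q$ of planar graphs and constants $\epsilon_0,c>0$ such that, for infinitely many $n$, every $\epsilon_0$-tester for $\mathcal Q$ needs $\Omega(n^c/p)$ bits in $p$ insertion-only passes, and $\Omega(n^c)$ queries in the augmented general graph model. This holds even if the input is promised to be planar.
\end{theorem}

\subsection{Our techniques}
Fichtenberger and Peng \cite{FP22} observed that one pass over a stream answers a whole batch of queries, including queries for uniformly random edges. They used this to count subgraphs. Both parts of the observation matter here. Random edges remove the $\Omega(\sqrt n)$ barrier above. Batching lets us pay in passes only for the rounds of adaptivity of our tester, which are far fewer than its queries.

The tester tries to decompose the input. Each vertex samples short random walks, notes the vertex of \emph{largest degree} on each of them, and selects one of these as its center. In a minor-free graph, the vertex of largest degree has low entropy, although the endpoint of the walk may not. It follows that most adjacent vertices select the same center. We cut the edges between different clusters, retire the vertices whose degree is comparable to that of their center, and repeat. Every repetition lowers the degrees in a cluster by a large factor. With a nested schedule of walk lengths, a vertex that never retires has short low-degree paths to many vertices of much larger degree. In a minor-free graph, few vertices can have such paths.

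If the decomposition loses many edges, we reject. Otherwise, the remaining edges form a hierarchy of bounded depth, whatever the input is. If the input is far from $\PP$, this hierarchy contains many small forbidden subgraphs, and a shallow random exploration finds one.

\subsection{Other related work}
Local decompositions were introduced as partition oracles in \cite{HKNO09}, and random walks were used to build them in \cite{KSS21}. That entropy bounds make random walks from adjacent vertices similar is a known principle; see, e.g., \cite{BDKY15}. The selection of centers is min-wise hashing \cite{Bro97}. Alternating between localization and vertex deletion is the idea of the splitter game \cite{GKS17} and of Dvo\v r\'ak's Baker game \cite{Dvo20}. Global decompositions of minor-free graphs into parts of bounded treedepth are studied in \cite{DS20}. Section~\ref{sec:find} follows the approach of \cite{CS19,EN22,HKM25} to finding subgraphs; we give a proof because we need few rounds and cannot assume that $G$ is minor-free. Planarity of general graphs can be tested in the distributed setting, where all vertices take part \cite{LMR18}. Query algorithms have recently also been used in multi-pass streaming for bipartiteness and constraint satisfaction \cite{FR26,FMW26}.

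\section{Preliminaries}
\paragraph{Graphs.}
The input $G=(V,E)$ is simple and has $m\ge1$ edges. Degrees always refer to $G$. We let $\pi(v)=\deg(v)/2m$, and we ignore isolated vertices in Section~\ref{sec:dec}. We write $u\prec v$ if $u$ has smaller degree than $v$, breaking ties by identifiers. The graph $G$ is \emph{$\epsilon$-far} from a property if more than $\epsilon m$ edges must be inserted or deleted to obtain the property. An \emph{$\epsilon$-tester} accepts graphs with the property and rejects $\epsilon$-far graphs, each with probability at least $2/3$.

Fix $h\ge4$. By Mader's theorem \cite{Mad67}, there is an integer $k=k(h)$ such that every $K_h$-minor-free graph has average degree at most $k$. We use two more results from graph theory.

\begin{lemma}[weak coloring numbers, \cite{HOQ17}]\label{lem:wcol}
For every $t\ge1$ there is $w_t=O_h(t^{h-1})$ such that every $K_h$-minor-free graph has a vertex order $<$ with the following property. For each vertex $v$, there are at most $w_t$ vertices $x$ such that $x$ is the $<$-smallest vertex on some path of length at most $t$ from $v$ to $x$.
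\end{lemma}

\begin{lemma}[\cite{Din92}]\label{lem:ding}
For every $r$, the graphs without a path on $r$ vertices are well-quasi-ordered by the subgraph relation.
\end{lemma}

We write $\HH$ and $\II$ for entropy and mutual information, with natural logarithms.

\paragraph{Graph query algorithms.}
The \emph{augmented general graph model} offers queries for a uniformly random edge, the degree of a vertex, the $i$-th neighbor of a vertex, and the adjacency of a pair. In the \emph{relaxed} model of \cite{FP22}, a neighbor query returns a random neighbor. Random edges and neighbors may then deviate from uniform by $n^{-c}$ in each outcome, and may fail with probability $n^{-c}$, for a constant $c$ of our choice. An algorithm is \emph{$r$-round adaptive} \cite{CG18} if it asks its queries in $r$ batches, each depending only on its coins and on the answers to earlier batches.

\paragraph{Streaming algorithms.}
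We use the following transformation.

\begin{lemma}[\cite{FP22}]\label{lem:fp}
Consider an $r$-round adaptive algorithm with $q$ queries and $s$ bits of memory. If it works in the augmented general graph model, it can be simulated by $r$ insertion-only passes with $O(q\log n+s)$ bits. If it works in the relaxed model, it can be simulated by $r$ turnstile passes with $O(q\log^4n+s)$ bits.
\end{lemma}

\section{Decomposing graphs of unbounded degree}\label{sec:dec}
In this section, we define a random decomposition of an arbitrary graph. We show that it loses few edges if the graph is minor-free, and that it always leaves a simple structure.

\subsection{Clustering by random walks}
Let $A$ be a spanning subgraph of $G$. In one step, the \emph{$A$-walk} picks a uniformly random edge of $G$ at the current vertex. It crosses this edge if the edge is in $A$, and stays otherwise. This walk is reversible with respect to $\pi$.

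A \emph{random $t$-walk through $u$} is obtained by choosing $i\in\{0,\dots,t\}$ uniformly and joining two independent $A$-walks from $u$ of lengths $i$ and $t-i$. If $u\sim\pi$, the result is a stationary walk with $u$ at a uniformly random position. The \emph{peak} of a walk is its $\prec$-largest vertex. Let $p_u$ be the distribution of the peak of a random $t$-walk through $u$. Put $\Lambda=2\ln w_t+\ln(t+1)$. For $t\ge2$, we have $1\le\Lambda=O_h(\ln t)$.

\begin{lemma}\label{lem:entropy}
Let $G$ be $K_h$-minor-free. Let $X_0,\dots,X_t$ be a stationary $A$-walk with peak $Y$, and let $X$ be the vertex at a fixed or random position of this walk. Then $\HH(Y\mid X)\le\Lambda$.
\end{lemma}
\begin{proof}
Let $W$ be the smallest vertex of the walk in the order of Lemma~\ref{lem:wcol}. Given any vertex of the walk, there are at most $w_t$ candidates for $W$. Hence $\HH(W\mid X)\le\ln w_t$ and $\HH(W\mid Y)\le\ln w_t$.

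By Gibbs' inequality, $\HH(Y)\le\E\ln(1/\pi(Y))$. By stationarity, $\Pr[W=x]\le(t+1)\pi(x)$ for every $x$. Since $\pi(W)\le\pi(Y)$, we get
\[
\HH(W)\ge\E\ln\frac1{(t+1)\pi(W)}\ge\HH(Y)-\ln(t+1).
\]
Therefore $\HH(Y\mid W)=\HH(Y)+\HH(W\mid Y)-\HH(W)\le\ln w_t+\ln(t+1)$. The claim follows from $\HH(Y\mid X)\le\HH(W\mid X)+\HH(Y\mid W)$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $G$ be $K_h$-minor-free, let $t\ge2$, and let $(u,v)$ be one step of the stationary $A$-walk. Then $\E\|p_u-p_v\|_1\le5\sqrt{\Lambda/t}$.
\end{lemma}
\begin{proof}
We use the notation of Lemma~\ref{lem:entropy}. Let $p^i_u$ be the law of $Y$ given $X_i=u$, so that $p_u$ is the average of $p^0_u,\dots,p^t_u$. Let $p^i_{uv}$ be the law of $Y$ given $X_i=u$ and $X_{i+1}=v$. By the Markov property and the chain rule,
\[
\sum_{i<t}\II(Y;X_{i+1}\mid X_i)\le\sum_{i<t}\II(Y;X_{i+1}\mid X_0,\dots,X_i)\le\HH(Y\mid X_0)\le\Lambda .
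\]
Pinsker's inequality and Cauchy--Schwarz give $\sum_{i<t}\E\|p^i_{uv}-p^i_u\|_1\le\sqrt{2t\Lambda}$. Reversing time, we also get $\sum_{i<t}\E\|p^i_{uv}-p^{i+1}_v\|_1\le\sqrt{2t\Lambda}$. We pair $p^i_u$ with $p_v^{i+1}$ for $i<t$, and $p_u^t$ with $p_v^0$. This yields
\[
\E\|p_u-p_v\|_1\le\frac{2\sqrt{2t\Lambda}+2}{t+1}\le5\sqrt{\Lambda/t}. \qedhere
\]
\end{proof}

Algorithm~\ref{alg:cluster} uses these distributions to give each vertex a \emph{center}.

\begin{algorithm}[h]
\caption{Selecting centers}\label{alg:cluster}
\begin{algorithmic}[1]
\Procedure{Cluster}{$A,t,M$}
\State choose a uniformly random linear order on $V\times[M]$
\ForAll{$u\in V$, independently}
\State sample $M$ random $t$-walks through $u$ with respect to $A$
\State $S_u\gets\{(x,i)\in V\times[M]: x\text{ is the peak of at least $i$ of these walks}\}$
\State $c(u)\gets x$, where $(x,i)$ is the first element of $S_u$
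\EndFor
\State \Return $c$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:cluster}
There is a constant $C_0=C_0(h)\ge1$ such that the following holds. If $G$ is $K_h$-minor-free, $t\ge2$ and $M\ge e^{3t}$, then the expected number of edges $uv\in A$ with $c(u)\ne c(v)$ is at most $C_0t^{-1/3}m$.
\end{lemma}
\begin{proof}
Let $\hat p_u$ be the empirical distribution of the $M$ peaks sampled by $u$. The centers of $u$ and $v$ agree if the first element of $S_u\cup S_v$ lies in $S_u\cap S_v$. Given the samples, they thus differ with probability at most $|S_u\triangle S_v|/M=\|\hat p_u-\hat p_v\|_1$.

Let $u\sim\pi$. By Lemma~\ref{lem:entropy} and Markov's inequality, the vertices $x$ with $p_u(x)<e^{-t}$ have total $p_u$-mass at most $\Lambda/t$ in expectation. They contribute at most $2\Lambda/t$ to $\E\|\hat p_u-p_u\|_1$. There are at most $e^t$ other vertices, and they contribute at most $\sum_x\sqrt{p_u(x)/M}\le\sqrt{e^t/M}\le e^{-t}$.

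A stationary step $(u,v)$ crosses each edge of $A$ with probability $1/m$. By Lemma~\ref{lem:smooth}, the expectation in question is at most $(5\sqrt{\Lambda/t}+4\Lambda/t+2e^{-t})m=O_h(t^{-1/3}m)$.
\end{proof}

\subsection{The decomposition}
We run \textsc{Cluster} in $J$ \emph{phases} with varying walk lengths. Let $N_0=1$, and for $i=1,\dots,k+1$ define
\[
\tau_i=\big\lceil(32(k+1)C_0N_{i-1}/\epsilon)^3\big\rceil,\qquad N_i=N_{i-1}(\tau_i+1).
\]
Put $J=N_k$, $T=\tau_{k+1}$, and $L_i=J/N_i$ for $0\le i\le k$. Both $J$ and $T$ are $(1/\epsilon)^{O_h(1)}$. The \emph{type} of phase $j\in[J]$ is the smallest $i\in[k+1]$ such that $L_{i-1}$ divides $j-1$. It exists because $L_k=1$. A phase $j$ of type $i$ uses the walk length $t_j=\tau_i$. We record two facts:
\begin{itemize}
\item at most $N_{i-1}$ phases have type $i$;
\item if $L_{i-1}$ divides $j-1$, then $t_j\le\tau_i$.
\end{itemize}
The remaining parameters are
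\[
M=\lceil e^{3T}\rceil,\quad
\theta=\frac{\epsilon}{128kJMT(T+1)},\quad
\delta=\frac{\epsilon}{8JM},\quad
K=\Big\lceil\frac{2(T+1)}{\theta\delta}\Big\rceil .
\]

\begin{algorithm}[h]
\caption{Decomposing the input graph}\label{alg:dec}
\begin{algorithmic}[1]
\Procedure{Decompose}{$G$}
\State $A_1\gets G$; all vertices are active
\For{$j=1,\dots,J$}
\State $c_j\gets$ \textsc{Cluster}$(A_j,t_j,M)$
\State \emph{cut} every edge $uv\in A_j$ with $c_j(u)\ne c_j(v)$
\State \emph{retire} every active vertex $u$ with $\deg(u)\ge\theta\deg(c_j(u))$
\State \emph{settle} every uncut edge of $A_j$ that has a retired endpoint
\State $A_{j+1}\gets$ the edges of $A_j$ that are neither cut nor settled
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

An edge is \emph{lost} if Algorithm~\ref{alg:dec} does not settle it, i.e., if it is cut or belongs to $A_{J+1}$. Let $\lambda(G)$ be the expected fraction of lost edges. A vertex \emph{survives} if it never retires.

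\subsection{Minor-free graphs lose few edges}
The cut edges are bounded by Lemma~\ref{lem:cluster}. To bound the surviving vertices, we use the following configuration.

\begin{definition}[spider]
A \emph{spider} is a connected set $S$ of at most $kT$ vertices such that, for some $d\ge1$, all vertices of $S$ have degree at most $d$, and at least $k$ vertices of degree at least $d/\theta$ have a neighbor in $S$.
\end{definition}

\begin{lemma}\label{lem:block}
If $G$ is $K_h$-minor-free, then some set $B\subseteq V$ with $\pi(B)\le4kT\theta$ intersects every spider.
\end{lemma}
\begin{proof}
For $i\ge0$, take a maximal family of disjoint spiders that have a parameter $d\in(2^{i-1},2^i]$. Let $n_i$ be its size and $B_i$ its union. Then $B=\bigcup_iB_i$ intersects every spider.

The set $Z_i=\{v:\deg(v)>2^{i-1}/\theta\}$ is disjoint from $B_i$, as $\theta<1/2$. Contracting each spider of the family gives a minor with $n_i+|Z_i|$ vertices and at least $kn_i$ edges. Its average degree is at most $k$, so $n_i\le|Z_i|$. Hence
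\[
\sum_{v\in B}\deg(v)\le kT\sum_i2^i|Z_i|=kT\sum_v\ \sum_{i:\,2^i<2\theta\deg(v)}2^i\le4kT\theta\cdot2m . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:survive}
If $v$ survives, then the union of the walks sampled through $v$ in the $J$ phases contains a spider.
\end{lemma}
\begin{proof}
Let $D_j=\deg(c_j(v))$. Every vertex in the component of $v$ in $A_{j+1}$ has the center $c_j(v)$ in phase $j$ and is still active after this phase. So it has degree less than $\theta D_j$. In particular, $D_{j+1}<\theta D_j$ for $j<J$, and $\deg(v)<\theta D_J$.

Define $\rk(x)=|\{j\in[J]:\deg(x)<D_j\}|$. Then $\rk(v)=J$ and $\rk(c_j(v))=j-1$. One of the walks of phase $j$ contains a path $P_j\subseteq A_j$ from $v$ to $c_j(v)$ with at most $t_j$ edges. All vertices of $P_j$ have rank at least $j-1$.

We construct integers $0=a_0<a_1<\dots<a_k$ such that $L_i$ divides $a_i$ and the intervals $[a_i,a_i+L_i)$ are nested. Note that the first interval is $[0,J)$. Given $a_{i-1}$, let $j=a_{i-1}+1$, so that $t_j\le\tau_i$. Split $[a_{i-1},a_{i-1}+L_{i-1})$ into $\tau_i+1$ blocks of length $L_i$. The rank of $v$ lies in no block, and $P_j$ has at most $\tau_i$ other vertices. So some block $[a_i,a_i+L_i)$ contains the rank of no vertex of $P_j$. This is not the first block, because $c_j(v)$ has rank $a_{i-1}$. Hence $a_i>a_{i-1}$.

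Let $z_i$ be the first vertex of this path $P_j$ that has rank less than $a_i$, and let $Q_i$ be the part of $P_j$ before $z_i$. Then
\[
a_{i-1}\le\rk(z_i)<a_i,\qquad \rk(x)\ge a_i+L_i\ge a_k+1\quad\text{for all }x\in Q_i .
\]
So $z_1,\dots,z_k$ are distinct and have degree at least $D_{a_k}$. The set $Q_1\cup\dots\cup Q_k$ is connected through $v$, has at most $kT$ vertices, and contains a neighbor of each $z_i$. Its vertices have degree less than $D_{a_k+1}<\theta D_{a_k}$. Thus it is a spider with $d=\theta D_{a_k}$.
\end{proof}

\begin{lemma}\label{lem:complete}
If $G$ is $K_h$-minor-free, then $\lambda(G)\le\epsilon/16$.
\end{lemma}
\begin{proof}
The random choices of phase $j$ are independent of $A_j$. By Lemma~\ref{lem:cluster}, the expected fraction of cut edges is at most $\sum_{i=1}^{k+1}N_{i-1}C_0\tau_i^{-1/3}\le\epsilon/32$.

Let $B$ be the set from Lemma~\ref{lem:block}, and let $v\sim\pi$. Each of the $JM$ walks sampled through $v$ is stationary, so it meets $B$ with probability at most $(T+1)\pi(B)$. By Lemma~\ref{lem:survive}, $v$ survives with probability at most $JM(T+1)\cdot4kT\theta=\epsilon/32$. Both endpoints of an edge of $A_{J+1}$ survive, so $\E|E(A_{J+1})|\le\epsilon m/32$.
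\end{proof}

\subsection{The structure of the settled edges}
From now on, $G$ is an arbitrary graph. We call $w$ \emph{close to} $v$ if there are a spanning subgraph $A$ and an integer $r\le2T$ such that the $A$-walk from $v$ is at $w$ after $r$ steps with probability at least $K^{-2}$.

\begin{definition}[hierarchy]\label{def:hier}
Let $G'$ be a spanning subgraph of $G$. For a function $\ell:V\to[J+1]$, let $G'_j$ be the subgraph of $G'$ induced by the vertices of \emph{level} $\ell(v)\ge j$. We call $\ell$ a \emph{hierarchy} of $G'$ if $G'_{J+1}$ has no edges and, for every $j\le J$ and every component $C$ of $G'_j$ with at least two vertices,
\begin{enumerate}
\item $C$ contains at most $K$ vertices of level $j$, and
\item each of them is close to every vertex of $C$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:hier}
If $\lambda(G)\le\epsilon/4$, then one can delete at most $\epsilon m/2$ edges from $G$ such that the remaining graph $G'$ has a hierarchy.
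\end{lemma}
\begin{proof}
Call $u$ \emph{faint} in phase $j$ if $p_u(c_j(u))<\delta$, where $p_u$ refers to $A_j$ and $t_j$. Call an edge \emph{spurious} if, for some $j$, it belongs to $A_j$, is not cut in phase $j$, and has an endpoint that is faint in phase $j$.

Fix $A_j$ and an edge $uv\in A_j$. Condition on the random order of phase $j$ and on the walks through $v$. This fixes $x=c_j(v)$. If $p_u(x)<\delta$, then $x$ is the peak of one of the walks through $u$ with probability less than $M\delta$. Summing over both endpoints and all phases, an edge is spurious with probability at most $2JM\delta=\epsilon/4$. So in some execution, at most $\epsilon m/2$ edges are lost or spurious. Let $G'$ consist of the other edges. Let $\ell(v)$ be the phase in which $v$ retires, and let $\ell(v)=J+1$ if there is none.

An edge $uv\in G'$ is settled in phase $\min\{\ell(u),\ell(v)\}$, so $G'_{J+1}$ has no edges. Let $j\le J$, and let $C$ be a component of $G'_j$ with at least two vertices. Its edges belong to $A_j$, are not cut and are not spurious. Hence all vertices of $C$ have the same center $x$ in phase $j$, and none of them is faint in this phase.

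Let $P$ be the transition matrix of the $A_j$-walk. For $v\in C$, a random $t_j$-walk through $v$ visits $x$ with probability at least $\delta$. So $\sum_{r=0}^TP^r(v,x)\ge\delta/2$, and some $r\le T$ satisfies $P^r(v,x)\ge1/K$. If $w\in C$ has level $j$, then $\deg(w)\ge\theta\deg(x)$, and reversibility gives
\[
\sum_{r=0}^TP^r(x,w)=\frac{\deg(w)}{\deg(x)}\sum_{r=0}^TP^r(w,x)\ge\frac{\theta\delta}2 .
\]
Summed over all $w\in V$, the left side equals $T+1$. So $C$ has at most $K$ vertices of level $j$. Moreover, each of them satisfies $P^{r'}(x,w)\ge1/K$ for some $r'\le T$. Thus $P^{r+r'}(v,w)\ge K^{-2}$.
\end{proof}

\section{Testing monotone properties}
Fix a property $\PP$ as in Theorem~\ref{thm:stream}. We may assume that it contains all edgeless graphs, since otherwise it has no large members.

\subsection{Finding a forbidden subgraph}\label{sec:find}
Suppose that $G'$ has a hierarchy. A path in $G'_j$ has at most $K$ vertices of level $j$, and deleting them leaves at most $K+1$ paths in $G'_{j+1}$. By induction, $G'$ has no path on $(K+1)^{J+1}$ vertices.

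Consider the subgraph-minimal graphs outside $\PP$ that have no such path. By Lemma~\ref{lem:ding}, there are finitely many. Let $s$ be an upper bound on their numbers of vertices. Let $\FF$ be obtained by taking those with at most $n$ vertices and removing their isolated vertices. Then a graph on $n$ vertices that contains a member of $\FF$ is not in $\PP$. Conversely, a spanning subgraph of $G'$ that contains no member of $\FF$ is in $\PP$. We put
\[
\rho=\frac{\epsilon}{6s^{2}\,2^{s^2}\,((J+1)Ks)^{s}},\qquad b=2Ts+2s^2,\qquad R=(J+1)(2T+1).
\]

\begin{algorithm}[h]
\caption{Exploring a random neighborhood}\label{alg:explore}
\begin{algorithmic}[1]
\Procedure{Explore}{}
\State query $b$ random edges
\For{$R$ rounds}
\State query $b$ random neighbors of every vertex seen so far
\EndFor
\State \Return the graph formed by all edges seen
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:explore}
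If $G$ is $\epsilon$-far from $\PP$ and $\lambda(G)\le\epsilon/4$, then the graph returned by \textsc{Explore} contains a member of $\FF$ with probability at least $\xi:=K^{-2s}\rho^{2s^2}$.
\end{lemma}
\begin{proof}
Let $G'$ and $\ell$ be as in Lemma~\ref{lem:hier}. For every $j$ and every component of $G'_j$, number its vertices of level $j$ by distinct elements of $[K]$. The \emph{label} of a vertex consists of its level and its number.

\emph{A uniform family of copies.}
Take a maximal family of edge-disjoint copies of members of $\FF$ in $G'$. Deleting their edges from $G'$ gives a graph in $\PP$, so there are at least $\epsilon m/(2s^2)$ copies. We view each copy as an embedding, and we thin out the family in three steps.

First, we keep only embeddings of one graph $F\in\FF$ that all send each $x\in V(F)$ to vertices with the same label. We can do so while keeping a fraction of at least $2^{-s^2}((J+1)K)^{-s}$. This assigns a level $\ell(x)$ to every $x\in V(F)$. We define $F_j$ in the same way as $G'_j$.

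Second, we give every vertex of $G$ a random \emph{role} in $V(F)$, and we keep the embeddings that send each $x$ to a vertex of role $x$. Some choice of roles keeps a fraction of at least $s^{-s}$. At least $3\rho m$ embeddings remain.

Third, while some vertex $v$ is used by at least one but fewer than $\rho\deg(v)$ embeddings, we discard these embeddings. This discards at most $2\rho m$ embeddings in total.

The resulting family $\Phi$ has at least $\rho m$ members and the following properties.
\begin{enumerate}
\item[(a)] Let $\phi\in\Phi$ and $xy\in E(F)$. With probability at least $\rho$, a random neighbor of $\phi(x)$ equals $\phi'(y)$ for some $\phi'\in\Phi$ with $\phi'(x)=\phi(x)$.
\item[(b)] If $\phi,\phi'\in\Phi$ agree at $x$, and $x$ and $y$ are connected in $F_{\ell(y)}$, then $\phi$ and $\phi'$ agree at $y$.
\end{enumerate}
Property (a) holds by the third step and edge-disjointness. For (b), note that $\phi(y)$ and $\phi'(y)$ lie in the same component of $G'_{\ell(y)}$ and have the same label.

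\emph{Assembling a copy.}
For the analysis, we describe a search that knows $G'$ and $\Phi$, but sees vertices and edges only by drawing random neighbors of vertices it has already seen. Let $C$ be a component of some $F_j$, and let $N(C)$ be its set of neighbors in $V(F)\setminus C$. Let $\phi\in\Phi$, and suppose that $\phi(x)$ has been seen for some $x\in C$. The goal of $\textsc{Search}(C,\phi,x)$ is a map $\psi:C\cup N(C)\to V$ that respects roles and agrees with $\phi$ on $N(C)$, such that the image of every edge of $F$ with an endpoint in $C$ has been seen.

We may take $j$ to be the smallest level in $C$. Let $Z$ be the set of vertices of level $j$ in $C$, and set $\psi=\phi$ on $Z\cup N(C)$. All vertices of $N(C)$ have level less than $j$. So by (b), every $\phi'\in\Phi$ that agrees with $\phi$ at one vertex of $Z$ agrees with $\phi$ on all of $Z\cup N(C)$. The search proceeds as follows.
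\begin{enumerate}
\item For each $z\in Z\setminus\{x\}$, the vertex $\phi(z)$ is close to $\phi(x)$. Run the corresponding walk from $\phi(x)$. It takes at most $2T$ rounds and reaches $\phi(z)$ with probability at least $K^{-2}$.
\item For each edge $zy$ of $F$ with $z\in Z$ and $y\in Z\cup N(C)$, draw a random neighbor of $\phi(z)$. By (a) and the remark above, it is $\phi(y)$ with probability at least $\rho$.
\item For each component $C'$ of $C-Z$, choose an edge $zx'$ of $F$ with $z\in Z$ and $x'\in C'$. Draw a random neighbor of $\phi(z)$. With probability at least $\rho$, it is $\phi'(x')$ for some $\phi'\in\Phi$ that agrees with $\phi$ on $Z\cup N(C)\supseteq N(C')$. Call $\textsc{Search}(C',\phi',x')$ to define $\psi$ on $C'$.
\end{enumerate}
If all draws succeed, the goal is met by induction on $|C|$.

To start, take each component $C$ of $F$ and fix an edge $xy$ in it. With probability at least $\rho$, a random edge of $G$ is $\phi(x)\phi(y)$ for some $\phi\in\Phi$. We then call $\textsc{Search}(C,\phi,x)$. The combined map $\psi$ is injective because it respects roles. So if all draws succeed, we have seen a copy of $F$.

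In total, the search runs at most $s$ walks and makes at most $2s^2$ other draws. Thus it uses at most $b$ samples and succeeds with probability at least $\xi$. The recursion has depth at most $J+1$, and each call takes $2T+1$ rounds before its recursive calls start in parallel. Hence we can supply the search with fresh samples taken from one execution of \textsc{Explore}, which then sees the same copy of $F$.
\end{proof}

\subsection{The round-adaptivity of the decomposition}
A direct local simulation of Algorithm~\ref{alg:dec} is too adaptive. Each step of an $A_j$-walk would wait for a simulation of the earlier phases, so the number of rounds would multiply from phase to phase. We avoid this by sampling both outcomes of every step in advance.

\begin{lemma}\label{lem:local}
One can sample a random edge and decide whether it is lost in an independent execution of \textsc{Decompose} with $2^{\poly(1/\epsilon)}$ queries in $JT+2$ rounds.
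\end{lemma}
\begin{proof}
A \emph{step tree} at $u$ is a complete binary tree of depth $T$ whose root holds $u$. An inner node that holds $x$ draws a random neighbor $y$ of $x$, and its two children hold $y$ and $x$. For any $A$, we obtain an $A$-walk from $u$ by descending to the first child if $xy\in A$, and to the second child otherwise. A step tree can be built in $T$ rounds without knowing $A$.

We give each vertex $2M$ independent step trees for each phase, and we read its walks from these trees. This does not change the distribution of the execution. Whether an edge $xy$ belongs to $A_j$ is determined by the centers of $x$ and $y$ in the phases before $j$, and by the degrees of $x$, $y$ and these centers. Hence $c_j(u)$ is determined by the trees of $u$, the earlier centers of the vertices in these trees, the corresponding degrees, and random choices that need no queries.

Let $U_0$ consist of the endpoints of a random edge. For $i=1,\dots,J$, build in parallel the trees of all vertices in $U_{i-1}$ whose trees have not been built yet. Let $U_i$ be the set of all vertices that occur in a tree so far. Finally, query the degrees of the vertices in $U_J$. By induction on $j$, this determines $c_1,\dots,c_j$ on $U_{J-j}$. So it determines whether the sampled edge is lost. The random orders are needed only on $U_J\times[M]$, and $|U_J|\le2(JM2^{T+2})^J=2^{\poly(1/\epsilon)}$.
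\end{proof}

\begin{algorithm}[h]
\caption{Testing the property $\PP$}\label{alg:test}
\begin{algorithmic}[1]
\Procedure{Test}{$\epsilon$}
\State run the procedure of Lemma~\ref{lem:local} independently $\lceil1000/\epsilon\rceil$ times in parallel
\If{more than an $\epsilon/8$ fraction of the sampled edges is lost} \textbf{reject}\label{line:lost}
\EndIf
\State run \textsc{Explore} independently $\lceil3/\xi\rceil$ times in parallel
\If{one of the returned graphs contains a member of $\FF$} \textbf{reject}\label{line:found}
\EndIf
\State \textbf{accept}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
Consider Algorithm~\ref{alg:test}. If $G\in\PP$, then $\lambda(G)\le\epsilon/16$ by Lemma~\ref{lem:complete}. By the Chernoff bound, line~\ref{line:lost} rejects with probability at most $0.05$, and line~\ref{line:found} never rejects.

Now let $G$ be $\epsilon$-far from $\PP$. If $\lambda(G)>\epsilon/4$, then line~\ref{line:lost} rejects with probability at least $0.95$. Otherwise, Lemma~\ref{lem:explore} shows that the algorithm rejects with probability at least $1-e^{-3}>0.95$.

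The algorithm needs $JT+R+3=(1/\epsilon)^{O_h(1)}$ rounds, and its number of queries is bounded in terms of $\epsilon$ and $\PP$. If $\PP$ is minor-closed, it has finitely many excluded minors \cite{RS04}. A subgraph-minimal graph that contains one of them as a minor is covered by $O_\PP(1)$ paths. So we can take $s=O_\PP((K+1)^{J+1})=2^{\poly(1/\epsilon)}$. Then $1/\xi$ and the number of queries are at most $2^{2^{\poly(1/\epsilon)}}$.

Finally, for every fixed $\eta>0$, an edge can be sampled within total variation distance $\eta$ of uniform by $\tilde O_\eta(n/\sqrt m)$ degree and neighbor queries in expectation \cite{ER18}. We use this sampler with $\eta=1/(10f(\epsilon))$ for all random edge queries.
\end{proof}

\subsection{Insertion-only and turnstile streaming algorithms}
\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Algorithm~\ref{alg:test} stores $O_\epsilon(1)$ identifiers and degrees, together with $O_\epsilon(1)$ further bits. In the augmented general graph model, a random neighbor is obtained by a degree query followed by a neighbor query, which at most doubles the number of rounds. Lemma~\ref{lem:fp} gives the insertion-only algorithm.

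In the relaxed model, the answer to each query is within total variation distance $O(n^{2-c})$ of the ideal one. With $c=3$, the error probability grows by $O(f(\epsilon)/n)$. This is at most $0.1$ unless $n=O(f(\epsilon))$, in which case we store the whole graph. Lemma~\ref{lem:fp} gives the turnstile algorithm. In both cases we enlarge $f$ to absorb the memory bounds.
\end{proof}

\section{A hard property of planar graphs}
We construct many planar graphs that are pairwise far from isomorphic. Let $L$ be a large multiple of $8$. By the Gilbert--Varshamov bound, there is a family $\mathcal S$ of $4N$ subsets of $[L]$, where $N=2^{\Theta(L)}$, such that each set has size $L/2$ and any two share at most $3L/8$ elements.

For $S\in\mathcal S$, the graph $\Gamma_S$ has a \emph{root} $x$. For each $i\in S$, it has $4^{L-i}$ further vertices, each joined to $x$ by $4^i$ internally disjoint paths of length two. We call these paths the \emph{links of class $i$}. Each class in $S$ has $4^L$ links. The graph $\Gamma_S$ is planar and has $L4^L$ edges. We add isolated vertices so that it also has $L4^L$ vertices. All degrees lie in $\{0,2,4,4^2,\dots,4^L,(L/2)4^L\}$, so two distinct degrees differ by a factor of at least two. For $X\subseteq\mathcal S$, let $G_X$ be the disjoint union of the graphs $\Gamma_S$ with $S\in X$.

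\begin{lemma}\label{lem:far}
Let $|X|=|X'|$. Under any identification of their vertex sets, $G_X$ and $G_{X'}$ differ in at least $|X\setminus X'|\cdot L4^L/40$ edges.
\end{lemma}
\begin{proof}
Suppose that they differ in $D$ edges. If a vertex has different degrees in the two graphs, the number of differing edges at this vertex is at least half of its degree in $G_X$. So these vertices have total degree at most $4D$ in $G_X$.

Call a link of $G_X$ \emph{damaged} if one of its edges is missing from $G_{X'}$ or one of its vertices changes its degree. At most $5D$ links are damaged. An undamaged link is a link of the same class and with the same root in $G_{X'}$, since degrees identify roots and classes.

Let $S\in X\setminus X'$. In $G_{X'}$, the root of $\Gamma_S$ is either not a root or the root of some $\Gamma_{S'}$ with $S'\ne S$. So for at least $L/8$ classes in $S$, all links of $\Gamma_S$ are damaged. Hence $5D\ge|X\setminus X'|\cdot(L/8)4^L$.
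\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Index $\mathcal S$ as $S_{a,j,\sigma}$ with $a\in\{1,2\}$, $j\in[N]$ and $\sigma\in\{0,1\}$. Let $\mathrm{Enc}:\{0,1\}^r\to\{0,1\}^N$ be a code with distance at least $N/4$ and $r=\Omega(N)$. For $y_1,y_2\in\{0,1\}^r$, put
\[
X(y_1,y_2)=\{S_{a,j,\mathrm{Enc}(y_a)_j}:a\in\{1,2\},\ j\in[N]\}.
\]
The graph $G_{X(y_1,y_2)}$ has $n=m=2NL4^L$, so $r=n^{\Omega(1)}$. By Lemma~\ref{lem:far}, the graphs of two distinct pairs differ in at least $m/320$ edges under any identification.

Let $\mathcal Q$ consist of the graphs isomorphic to some $G_{X(y_1,y_2)}$, for any $L$, such that $y_1$ and $y_2$ have disjoint supports. If the supports intersect, then $G_{X(y_1,y_2)}$ is $\epsilon_0$-far from $\mathcal Q$ for $\epsilon_0=1/400$.

Two players who hold $y_1$ and $y_2$ can each build their half of the graph. A $p$-pass tester with $\sigma$ bits of memory thus solves set disjointness with $O(p\sigma)$ bits of communication. Using public coins, they can also simulate a $q$-query tester with $O(q\log n)$ bits, since each query can be answered by one player. Set disjointness on $r$ elements requires $\Omega(r)$ bits \cite{KS92}, which proves both bounds.
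\end{proof}

\section{Conclusion}
We showed that every minor-closed property of general graphs is testable in $\poly(1/\epsilon)$ passes and $O_\epsilon(\log n)$ space, by giving a constant-query tester with few rounds of adaptivity. The result covers all monotone properties of graphs that exclude a fixed minor, but it does not extend to all properties of planar graphs.

Our dependence on $\epsilon$ is large, and two questions remain. Can planarity of general graphs be tested with $\poly(\epsilon^{-1}\log n)$ space and passes, as in the bounded-degree case? Do $O(1/\epsilon)$ passes suffice for $O_\epsilon(\log n)$ space?

\end{document}
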